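# The Chern–Ricci flow through singularities on compact complex surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Chern–Ricci flow from any Hermitian metric on any compact complex surface performs the minimal model program. At each non-collapsing singular time it contracts disjoint $(-1)$-curves and continues uniquely on the blow-down. It is smooth away from the contracted points and continuous in the Gromov–Hausdorff topology. This proves the contraction conjecture of Tosatti and Weinkove without the torsion hypothesis of earlier work. On surfaces of general type, the normalized flow converges to the Kähler–Einstein canonical model. For collapsing singularities, we disprove the conjecture that Hopf surfaces always collapse to a circle, and we show that the Type I scalar curvature bound fails.

## 1. Introduction

Let $(M,\omega_0)$ be a compact connected Hermitian surface, and write $dd^c=i\partial\bar\partial$. The Chern–Ricci flow [Gi, TW1] is
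$$\partial_t\omega=-\operatorname{Ric}(\omega),\qquad \omega(0)=\omega_0. \tag{1.1}$$

For smooth real $(1,1)$-forms, not necessarily closed, write $P\sim P'$ if $P-P'\in dd^cC^\infty(M)$. Call $P$ *ample* if it is equivalent to a Hermitian metric. Call $P$ *big* if $P+dd^cu\ge c\,\omega_0$ for some quasi-plurisubharmonic $u$ and some $c>0$. Set
$$\alpha_t=\omega_0-t\operatorname{Ric}(\omega_0),\qquad T=\sup\{t:\alpha_t\text{ is ample}\},\qquad T^*=\sup\{t:\alpha_t\text{ is big}\}.$$
Tosatti and Weinkove [TW1] proved that $T$ is the maximal smooth existence time, and Zheng [Zh] extended this to almost complex manifolds. We study what happens at and after $T$ on complex surfaces.

Suppose that $\omega_0$ is Gauduchon, meaning $dd^c\omega_0=0$, that $T<\infty$, and that the volume does not tend to zero. Tosatti and Weinkove conjectured that the flow then blows down finitely many $(-1)$-curves and continues uniquely on the new surface, with global Gromov–Hausdorff convergence and smooth convergence away from the curves ([TW1], [TW2, §1]).

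### Previous results

- For Kähler $\omega_0$, this is a theorem of Song and Weinkove [SW], within the program of Song and Tian [ST].
- Smooth convergence away from the curves was proved in [TW2]. Dang [Da] has related results in higher dimensions.
- Gromov–Hausdorff convergence to some distance on the blow-down $\pi:M\to N$ was proved in [TW2] under the hypothesis
$$d\omega_0=\pi^*d\beta\quad\text{for a smooth real }(1,1)\text{-form }\beta\text{ on }N. \tag{$*$}$$
Under the same hypothesis, Nie [Ni] and Tô [Tô] continued the flow, and Tô proved backward Gromov–Hausdorff convergence. Condition $(*)$ forces the torsion to vanish along the exceptional curves, so it fails in general [TW2].
- On *minimal* surfaces of general type, Sun [Su] recently proved Gromov–Hausdorff convergence of the normalized flow from any Hermitian metric.

### New results

**Theorem A.** *Let $(M,\omega_0)$ be any compact connected Hermitian surface. There are times $0=T_0<T_1<\dots<T_{m+1}=T^*$, with $m\geq0$ and $T_1=T$, and maps $M=M_0\to\dots\to M_m$, each blowing down disjoint $(-1)$-curves, with the following properties. Let $Z_k$ be the exceptional set of $\pi_k:M\to M_k$. Put $k(t)=k$ for $T_k\le t<T_{k+1}$, and let*
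$$\mathcal M=\{(x,t)\in M\times[0,T^*):x\notin Z_{k(t)}\}.$$

1. *There is a unique smooth solution of (1.1) on $\mathcal M$ whose potential*
$$\int_0^t\log\frac{\omega(s)^2}{\pi_{k(s)}^*\Omega_{k(s)}}\,ds$$
*is bounded on $\mathcal M\cap\{t\le S\}$ for every $S<T^*$. Here $\Omega_k$ is any smooth volume form on $M_k$.*
2. *The metric completion of $(M\setminus Z_{k(t)},\omega(t))$ is $M_{k(t)}$, with a distance $d_t$ inducing its usual topology.*
3. *The path $t\mapsto(M_{k(t)},d_t)$ is Gromov–Hausdorff continuous on $[0,T^*)$, including at every surgery time.*
4. *If $\omega_0$ is Gauduchon and $T^*<\infty$, the volume tends to zero as $t\to T^*$. If $K_M$ is pseudoeffective, then $T^*=\infty$. If $T^*=\infty$, then $M_m$ is minimal.*
5. *If $M$ is of general type, then $(M_m,t^{-1/2}d_t)$ converges in the Gromov–Hausdorff sense, as $t\to\infty$, to the canonical model with its orbifold Kähler–Einstein metric.*

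By (4), a non-collapsing Gauduchon singularity has $T<T^*$, so (1)–(3) give the conjectured contraction and continuation.

The continued metric is smooth on $M_k$ minus the finite set $\pi_k(Z_k)$. One cannot require smoothness at these points. Indeed $d\omega(t)=d\omega_0$ on $\mathcal M$, so a continuation that is smooth on all of $M_1$ would imply $(*)$.

At the collapsing time $T^*$, two natural expectations fail. First, Tosatti and Weinkove [TW3, §4.4] conjectured that on the Hopf surfaces
$$H=(\mathbb C^2\setminus0)/\langle\operatorname{diag}(\lambda_1,\lambda_2)\rangle,\qquad |\lambda_1|=|\lambda_2|\ne1,$$
the flow from any Gauduchon metric collapses to a circle. Second, the scalar curvature bound $R\le C/(T-t)$ holds for Zheng's homogeneous solutions [Zh, §8], and Jian and Song [JS] recently proved it for all compact Kähler–Ricci flows.

**Theorem B.**

1. *Every such $H$ has Gauduchon metrics, arbitrarily $C^\infty$-close to the standard one, for which $\operatorname{diam}(H,\omega(t))\to0$ as $t\to T$.*
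2. *There is a Hermitian metric on $\mathbb P^1\times\mathbb P^1$ with $T<\infty$ whose potential is unbounded as $t\to T$, and for which*
$$\limsup_{t\to T}\,(T-t)^p\sup_M R(t)=\infty\qquad\text{for every }p<2.$$

Two estimates replace $(*)$ in the proof of Theorem A. Proposition 4.1 shows that a point near the exceptional set can be joined by a short path to the boundary of a small neighborhood. It rests on an upper volume bound and the conservation of $d\omega$. Proposition 5.2 shows that this boundary has small diameter once the contraction has occurred. It uses a conical barrier to absorb the torsion.

### Quoted results

We use standard surface theory [BHPV] and the following facts.

**(F1)** [Tô, Theorem C]. For a smooth real $(1,1)$-form $\eta$, the flow $\partial_t\omega=-\operatorname{Ric}(\omega)-\eta$ from a Hermitian metric $\omega'$ exists as long as $\omega'-t(\operatorname{Ric}(\omega')+\eta)$ is ample.

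**(F2)** (The pointwise computation in [TW1, Proposition 3.1].) Let $\omega'$ be Hermitian with $d\omega'=\lambda\,d\omega_0$, where $0<\lambda\le2$ is constant. Put $\tau=\operatorname{tr}_{\omega_0}\omega'$ and $\Lambda=\operatorname{tr}_{\omega'}\omega_0$. Wherever $\tau\ge1$,
$$\operatorname{tr}_{\omega'}dd^c\log\tau\ge-\tau^{-1}\operatorname{tr}_{\omega_0}\operatorname{Ric}(\omega')-C\tau^{-2}|\partial\tau|_{\omega'}\Lambda^{1/2}-C\Lambda,$$
where $C$ depends only on $\omega_0$.

**(F3)** ([Ch] and Schauder theory.) Suppose $\dot\Phi=\log((\gamma_t+dd^c\Phi)^2/\omega_0^2)$ locally, where $t\mapsto\gamma_t$ is Lipschitz with values in $C^\infty$. A bound for $|\Phi|$ and positive upper and lower bounds for $\gamma_t+dd^c\Phi$ give interior parabolic $C^{2,\alpha}$ bounds for $\Phi$ and all its spatial derivatives.

**(F4)** [De]. Let $u$ be quasi-psh with $dd^cu\ge\gamma$, where $\gamma$ is smooth, and let $\epsilon>0$. There is $u'$ with $dd^cu'\ge\gamma-\epsilon\omega_0$ which is smooth off its poles and is locally $c\log\sum|g_j|^2+O(1)$, with $g_j$ holomorphic. If $u$ is bounded, $u'$ can be taken smooth.

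**(F5)** If $dd^cP=0$ and $\omega_G$ is Gauduchon, then $(\int P\wedge\omega_G)^2\ge\int P^2\int\omega_G^2$ [Bu]. If $\int P\wedge\omega_G\ge0$ for every Gauduchon $\omega_G$, then $P+dd^cu\ge0$ for some quasi-psh $u$ [La].

## 2. The sequence of contractions

Curves are compact and irreducible. For each curve $\Gamma$, fix a defining section and a bundle metric with $|s_\Gamma|\le1$. For a real divisor $D=\sum a_\Gamma\Gamma$, put
$$L_D=\sum a_\Gamma\log|s_\Gamma|^2.$$
Let $\theta_D$ be the smooth closed form equal to $-dd^cL_D$ off $D$. Write $P\cdot\Gamma=\frac1{2\pi}\int_\Gamma P$.

The next lemma uses gluing arguments as in [DP, Da].

**Lemma 2.1.**

(a) *$P$ is big if and only if $P\sim\beta+\theta_D$, with $\beta$ Hermitian and $D\ge0$.*

(b) *If $P\cdot\Gamma>0$ for every component of a finite union of curves $V$, then $P+dd^cf>0$ near $V$ for some $f\in C^\infty(M)$.*

(c) *A big form with positive degree on every curve is ample.*

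*Proof.* (a) Sufficiency follows from the Poincaré–Lelong formula. For necessity, take a potential $u$ as in (F4), and let $D$ be the divisorial part of its singularities. Then
$$P-\theta_D+dd^c(u-L_D)\ge c\,\omega_0,$$
and $u-L_D$ is locally bounded away from finitely many poles. Near each pole, replace this function by its maximum with $a|z|^2-a'$, where $a'\gg a\gg1$. The result is bounded and satisfies the same inequality. Smooth it using (F4).

(b) On the normalization of each component, $P$ has positive integral. Solving a Poisson equation gives $h$ with small logarithmic poles over $\operatorname{Sing}V$, and with $P|_V+dd^ch>0$ elsewhere. Near each singular point, take the regularized maximum with $a|z|^2-a'$ as above. Extend the result smoothly to $M$, keeping it equal to $a|z|^2-a'$ near these points. Adding a large multiple of $|s_V|^2$ gives positivity in the normal directions.

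(c) By (a), $P+dd^c(L_D+f_1)>0$ off $V=\operatorname{supp}D$ for some smooth $f_1$. Take $f$ from (b). Near $V$, replace $L_D+f_1$ by its regularized maximum with $f-a$, where $a\gg1$. ∎

We recall two facts about a finite union of curves $Z=\bigcup\Gamma_i$.

**(N1)** Suppose the intersection matrix of $Z$ is negative definite. If a real divisor $G$ is effective outside $Z$ and all $G\cdot\Gamma_i\le0$, then $G\ge0$. Indeed, its negative part satisfies $0\ge G\cdot G_-\ge-G_-^2$.

**(N2)** If $G=\sum a_i\Gamma_i\ge0$ and all $G\cdot\Gamma_i<0$, then $Z$ is negative definite. Indeed, all $a_i>0$, and
$$\Big(\sum x_ia_i\Gamma_i\Big)^2=\sum x_i^2a_i\,G\cdot\Gamma_i-\sum_{i<j}(x_i-x_j)^2a_ia_j\,\Gamma_i\cdot\Gamma_j.$$

Given the blow-downs, let $E_k=K_M-\pi_k^*K_{M_k}$ be the Jacobian divisor. It has support $Z_k$, and $0=E_0\le E_1\le\cdots$. Define
$$N_t=\int_0^tE_{k(s)}\,ds,\qquad P_t=\alpha_t-\theta_{N_t}.$$
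On the $k$-th time interval, $\dot P_t$ is a curvature form of $\pi_k^*K_{M_k}$.

**Proposition 2.2.** *The times and blow-downs can be chosen so that, for every $t<T^*$, the form $P_t$ is big and $P_t\cdot\Gamma\ge0$ for all curves, with equality exactly when $\Gamma\subset Z_{k(t)}$.*

*Proof.* The assertion holds at $t=0$. Suppose it holds up to and including $T_k<T^*$. Continue $P_t$ affinely using $E_k$. It keeps degree zero on the curves of $Z_k$.

For $T_k\le t<T^*$, write $\alpha_t\sim\beta+\theta_D$ by Lemma 2.1(a). For $\Gamma\subset Z_k$ we have $(D-N_t)\cdot\Gamma=-\beta\cdot\Gamma<0$. By (N1), $D-N_t\ge0$. Thus $P_t\sim\beta+\theta_{D-N_t}$ is big, and it has positive degree on all but finitely many curves.

Degrees are affine in time. So either no new curve reaches degree zero before $T^*$, in which case we stop, or there is a first time $T_{k+1}\in(T_k,T^*)$ when one does.

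In the second case, let $Z_{k+1}$ be the finite union of the curves of degree zero at $t=T_{k+1}$. Applying (N2) to the part of $D-N_t$ supported on $Z_{k+1}$ shows that $Z_{k+1}$ is negative definite. Hence the images in $M_k$ of the new curves span a negative definite lattice.

These images have negative $K_{M_k}$-degree, since their $P_t$-degrees have decreased to zero. By adjunction they are $(-1)$-curves, and by negative definiteness they are disjoint. Contract them to obtain $M_{k+1}$. The process terminates because $b_2$ decreases. ∎

Lemma 2.1(c) gives $T_1=T$. If $K_M$ is pseudoeffective, then every $\alpha_t$ is big. If $T^*=\infty$, then $K_{M_m}$ has nonnegative degree on every curve, so $M_m$ is minimal.

## 3. Construction of the flow

We treat two settings together.

- **Finite time.** Fix $S<T^*$, and take $I=[0,S]$ and $\pi=\pi_{k(S)}$.
- **Infinite time.** Assume $M$ is of general type. Take $I=[0,\infty)$, and let $\pi$ be the map to the canonical model.

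In both settings, let $Z$ be the exceptional set of $\pi$, and put $\ell=1+t$. Constants are uniform for $t\in I$.

By (N1), there is an effective divisor $A$ with support $Z$ and $A\cdot\Gamma=-1$ for all $\Gamma\subset Z$. Lemma 2.1(b) gives a function
$$\psi=L_A+\text{smooth}\le0$$
such that $\kappa=dd^c\psi|_{M\setminus Z}$ extends to a Kähler form near $Z$. If $Z$ is empty, take $\psi=0$.

Suppose $P$ is big, has nonnegative degrees, and has all its curves of degree zero in $Z$. Then $P-\delta\theta_A$ is ample for all small $\delta>0$. Indeed, Lemma 2.1(a) leaves only finitely many degrees to check, and Lemma 2.1(c) then applies.

Apply this to the forms $P_{T_k}$ with $T_k\in I$, and also to $P_S$ or to the final slope $\dot P$. By interpolation, for every small $\delta>0$,
$$P_t+dd^c(f_t+\delta\ell\psi)\ge c_\delta\,\ell\,\omega_0\quad\text{on }(M\setminus Z)\times I. \tag{3.1}$$
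Here $f_t\in C^\infty(M)$ depends on $\delta$. It is continuous and piecewise affine in $t$, with finitely many pieces.

### Approximate solutions

For $0<\varepsilon\le1$, solve successively on the time intervals
$$\omega=P_t+\varepsilon\omega_0+dd^c\varphi,\qquad \dot\varphi=\log\frac{\omega^2}{(e^{L_{E_k}}+\varepsilon)\omega_0^2},\qquad\varphi(0)=0.$$
Equivalently, $\partial_t\omega=-\operatorname{Ric}(\omega)-\eta_k$, where
$$\eta_k=\theta_{E_k}+dd^c\log(e^{L_{E_k}}+\varepsilon)\ge\frac{\varepsilon\,\theta_{E_k}}{e^{L_{E_k}}+\varepsilon}\ge-C\omega_0.$$
The forms $P_t+\varepsilon\omega_0$ are ample by Lemma 2.1(c), so (F1) gives a solution on $[0,T^*)$. At a break time, maximum principle arguments use the left derivative.

**Lemma 3.1.** *Uniformly in $\varepsilon$, on $(M\setminus Z)\times I$,*
$$\delta\psi-C_\delta\le\varphi/\ell-2\log\ell\le C\quad\text{for every }\delta>0, \tag{3.2}$$
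$$C^{-1}e^{C\psi}\omega_0\le\omega/\ell\le Ce^{-C\psi}\omega_0. \tag{3.3}$$

*Proof.* We adapt [TW2, §2], which uses Tsuji's barrier and a trick of Phong and Sturm. Put
$$\tilde\omega=\omega/\ell,\qquad \Box=\ell\partial_t-\operatorname{tr}_{\tilde\omega}dd^c,\qquad Q=\log(\tilde\omega^2/\omega_0^2),$$
$$\tau=\operatorname{tr}_{\omega_0}\tilde\omega,\qquad \Lambda=\operatorname{tr}_{\tilde\omega}\omega_0=e^{-Q}\tau\ge2e^{-Q/2},$$
$$q=\dot\varphi-2\log\ell=Q-\log(e^{L_{E_k}}+\varepsilon)\ge Q-\log2.$$

*The potential.* Fix a Gauduchon metric $\omega_G$ with $\int\omega_G^2=1$. Then $\int\tilde\omega\wedge\omega_G\le C$. The arithmetic-geometric mean inequality, Jensen's inequality and the integrability of $L_{E_k}$ give $\int q\,\omega_G^2\le C$. Integrating in time bounds the mean of $\varphi/\ell-2\log\ell$ from above. Since $dd^c(\varphi/\ell)\ge-C\omega_0$, this gives the upper bound in (3.2).

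At a spatial minimum of $\varphi-f_t-\delta\ell\psi-2\ell\log\ell$, (3.1) gives $\tilde\omega\ge c_\delta\omega_0$. The time derivative there is $q-\dot f_t-\delta\psi-2\ge-C_\delta$. This gives the lower bound in (3.2).

Now fix $\delta$ and set
$$v=(\varphi-f_t)/\ell-2\log\ell-\delta\psi+C_1,$$
with $C_1$ chosen so that $v\ge1$. By (3.2), $v\le C-\delta\psi$, and $v\to+\infty$ uniformly at $Z$. By (3.1) and (3.2),
$$\Box v\ge Q+c\Lambda-C\ge Q_++\tfrac c2\Lambda-C. \tag{3.4}$$

*The lower volume bound.* We have $\Box q=\operatorname{tr}_{\tilde\omega}\dot P_t-2\ge-C\Lambda-2$. Thus $\Box(q+Bv)\ge\Lambda-C$ for large $B$. At a minimum of $q+Bv$ occurring after the start of a time interval, we get $\Lambda\le C$, and hence $q\ge-C$. At break times $q$ jumps upward. Therefore $q+Bv\ge-C$ throughout, and
$$Q\ge q+L_{E_k}\ge C\psi-C.$$

*The upper metric bound.* We have $\ell\partial_t\tilde\omega=-\operatorname{Ric}(\tilde\omega)-\eta_k-\tilde\omega$. So (F2) gives, where $\tau\ge1$,
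$$\Box\log\tau\le C\tau^{-2}|\partial\tau|_{\tilde\omega}\Lambda^{1/2}+C\Lambda+C.$$
Consider a maximum of $G=\log\tau-Bv+1/v$ over a compact time interval starting at $0$. If it occurs at $t=0$, or if $\tau\le(B+1)v^{3/2}$ there, then $G$ is bounded above.

Otherwise, $\partial G=0$ gives $|\partial\tau|/\tau\le(B+1)|\partial v|$. The gradient term above is then at most $2v^{-3}|\partial v|^2+C\Lambda$, with $C$ independent of $B$. Since
$$\Box(1/v)=-v^{-2}\Box v-2v^{-3}|\partial v|^2,$$
(3.4) yields
$$0\le\Box G\le C\Lambda-B\big(Q_++\tfrac c2\Lambda\big)+C(B+1).$$
For large $B$, this bounds $\Lambda$ and $Q_+$ at the maximum. It therefore bounds $\tau=e^Q\Lambda$ there.

Hence $\tau\le Ce^{Bv}\le Ce^{-C\psi}$ everywhere. With the lower bound for $Q$, this proves (3.3). ∎

### The limit

The function $\Phi_\varepsilon=\int_0^t\log(\omega^2/\omega_0^2)\,ds$ satisfies the equation in (F3), with background form
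$$\alpha_t+\varepsilon\omega_0-\int_0^t\eta_{k(s)}\,ds.$$
Moreover $\eta_k\to0$ smoothly off $Z_k$ as $\varepsilon\to0$. For $t<T$, the approximations are just rescalings of the original smooth flow.

By Lemma 3.1 and (F3), a diagonal subsequence converges on $\mathcal M$ to a solution of
$$\dot\Phi=\log\frac{(\alpha_t+dd^c\Phi)^2}{\omega_0^2},\qquad\Phi(0)=0. \tag{3.5}$$
This solution is smooth by bootstrapping.

**From now on**, put
$$\varphi=\Phi-L_{N_t},\qquad \omega=\alpha_t+dd^c\Phi=P_t+dd^c\varphi.$$
Then $\omega$ solves (1.1) on $\mathcal M$, and (3.2) and (3.3) still hold. On $[0,S]$, the function $\varphi$ differs by a bounded amount from the potential in Theorem A(1).

**Lemma 3.2.** *Work in the finite-time setting, on $(M\setminus Z)\times[0,S']$ with $S'\le S$. Let $\Phi$ be any solution of (3.5) with $\Phi\ge L_{N_t}+\delta\psi-C_\delta$ for all $\delta>0$. Let $\Psi$ be a smooth subsolution, with $\alpha_t+dd^c\Psi>0$, $\Psi(0)\le0$ and $\Psi\le L_{N_t}+C$. Then $\Psi\le\Phi$.*

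*Proof.* Fix $\delta_0$ in (3.1). For large $C$, the function
$$\Xi=L_{N_t}+f_t+\delta_0\ell\psi-C\ell$$
is a strict subsolution with $\Xi(0)\le0$. By concavity of $\log\det$, so is $(1-a)\Psi+a\Xi$ for $0<a<1$. The function $(1-a)\Psi+a\Xi-\Phi$ tends uniformly to $-\infty$ at $Z$, so it is nonpositive by the maximum principle. Let $a\to0$. ∎

Any solution of (1.1) on $\mathcal M$ gives a solution of (3.5) by integrating $\log(\omega^2/\omega_0^2)$ in time. So Lemma 3.2 proves the uniqueness in Theorem A(1).

It also gives an upper volume bound. For $\lambda>1$, put
$$\Phi_\lambda(t)=\lambda^{-1}\Phi(\lambda t)-2t\log\lambda.$$
This is a subsolution, because
$$\alpha_t+dd^c\Phi_\lambda=(1-\lambda^{-1})\omega_0+\lambda^{-1}\omega(\lambda t).$$
Also $N_{\lambda t}/\lambda\ge N_t$, so $\Phi_\lambda\le L_{N_t}+C$. Hence $\Phi_\lambda\le\Phi$. In other words,
$$\Phi/t-2\log t\ \text{ is nonincreasing in }t. \tag{3.6}$$
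Thus $\dot\Phi\le\Phi/t+2\le\varphi/t+2$. Using (3.2), and smoothness near $t=0$, we obtain in both settings
$$(\omega/\ell)^2\le C\omega_0^2. \tag{3.7}$$

## 4. Short paths away from the exceptional set

Choose a smoothly bounded neighborhood $U$ of $Z$ such that $\kappa$ is Kähler near $\overline U$. Put $w=e^{b\psi}$, with $b>0$ so small that $\int_Uw^{-15}\kappa^2<\infty$. On $U\setminus Z$, define
$$\sigma=dd^cw=bw\kappa+w^{-1}dw\wedge d^cw,\qquad \mu=(1+|dw|_\kappa)\kappa^2.$$
Then $\sigma\ge bw\kappa$ and $\sigma\ge dw\wedge d^cw$. The measure $\mu$ is finite and absolutely continuous.

**Proposition 4.1.** *Let $\omega'$ be a Hermitian metric on $U\setminus Z$ with*
$$\omega'^2\le C_0\kappa^2,\qquad|d\omega'|_\kappa\le C_0.$$
*Assume that $\omega'\le\Theta$ for some smooth closed $(1,1)$-form $\Theta$ on $U\setminus Z$. Then, for every neighborhood $W\Subset U$ of $Z$ and every $x\in W\setminus Z$,*
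$$\min\{1,\operatorname{dist}_{\omega'}(x,U\setminus W)\}\le C\mu(W)^{1/20}.$$
*Distance is measured along paths avoiding $Z$, and $C$ depends only on $C_0,U,\psi,b$.*

By (3.7), this applies uniformly to $\omega'=\omega(t)/\ell$. Indeed $d\omega'=d\omega_0/\ell$, and we may take $\Theta=C\kappa+dd^c(\varphi/\ell)$.

The principle that volume bounds control distances comes from the Kähler theory of [GPSS]. The proof here uses no Green function or auxiliary Monge–Ampère equation.

*Proof.* **Step 1: an energy inequality.** Let $\xi$ be a Hermitian metric on $U\setminus Z$, and let $\phi$ be Lipschitz with compact support there. By Stokes' theorem,
$$\int\phi^2\sigma\wedge\xi=-2\int\phi\,d\phi\wedge d^cw\wedge\xi+\int\phi^2d^cw\wedge d\xi.$$
Cauchy–Schwarz and $dw\wedge d^cw\le\sigma$ give
$$\int\phi^2\sigma\wedge\xi\le4\int d\phi\wedge d^c\phi\wedge\xi+2\int\phi^2|d^cw\wedge d\xi|. \tag{4.1}$$

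**Step 2: a Sobolev inequality.** Put $\mathcal E(\phi)=\int d\phi\wedge d^c\phi\wedge\sigma$. Norms in this step refer to $\kappa$. The Sobolev inequality in real dimension four and Hölder's inequality give
$$\|\phi\|_{7/2}^2\le C\|d\phi\|_{15/8}^2\le C\Big(\int_Uw^{-15}\kappa^2\Big)^{1/15}\int|d\phi|^2w\,\kappa^2\le C\mathcal E(\phi).$$
Taking $\xi=\sigma$ in (4.1) gives
$$\int\phi^2|dw|^2w\,\kappa^2\le C\int\phi^2\sigma^2\le C\mathcal E(\phi).$$
Since $w^{-1}\in L^7$, it follows that
$$\int|\phi|^{5/2}|dw|\,\kappa^2\le\Big(\int\phi^2|dw|^2w\,\kappa^2\Big)^{1/2}\Big(\int|\phi|^3w^{-1}\kappa^2\Big)^{1/2}\le C\mathcal E(\phi)^{5/4}.$$
Therefore
$$\Big(\int|\phi|^{5/2}d\mu\Big)^{4/5}\le C\mathcal E(\phi). \tag{4.2}$$

**Step 3: test functions need not vanish near $Z$.** Choose a smooth convex function $\lambda$ which is constant on $(-\infty,-3]$, equals the identity on $[-\frac12,\infty)$, and has $\lambda''>0$ on $[-2,-1]$. By Stokes' theorem, the finite integral
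$$\int_{W\setminus Z} dd^c\big(j\lambda(\psi/j)\big)\wedge(\Theta+\sigma)$$
is independent of $j$ for large $j$. Its integrand is nonnegative, so
$$\int_{\{-2j<\psi<-j\}}d\psi\wedge d^c\psi\wedge(\Theta+\sigma)=O(j).$$
The cutoffs $\zeta_j=\min\{1,(2+\psi/j)_+\}$ therefore satisfy
$$\int d\zeta_j\wedge d^c\zeta_j\wedge(\omega'+\sigma)\to0.$$

Now let $\phi$ be bounded, locally Lipschitz on $U\setminus Z$, and zero outside $W$. Apply Steps 1 and 2 to $\zeta_j\phi$ and use Fatou's lemma. This shows that (4.2), and (4.1) with $\xi=\omega'$, hold for $\phi$ with the constants at most doubled.

**Step 4: De Giorgi iteration.** Let $F=\min\{1,\operatorname{dist}_{\omega'}(\cdot,U\setminus W)\}$. Then $dF\wedge d^cF\le\omega'$ almost everywhere. For $s\ge0$ and $0<h\le1$, put
$$V(s)=\mu\{F>s\},\qquad\phi_s=\min\{1,(F-s)_+/h\}.$$
Apply (4.2) to $\phi_{s+h}$, and then (4.1) to $\phi_s$:
$$\begin{aligned}
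V(s+2h)^{4/5}&\le C\mathcal E(\phi_{s+h})\le Ch^{-2}\int\phi_s^2\,\omega'\wedge\sigma\\
&\le Ch^{-2}\Big(h^{-2}\int_{\{F>s\}}\omega'^2+\int_{\{F>s\}}|dw|_\kappa\,\kappa^2\Big)\le Ch^{-4}V(s).
\end{aligned}$$
Thus $V(s+2h)\le C_2h^{-5}V(s)^{5/4}$. This also holds trivially for $h>1$.

Let $D^5=2^{30}C_2\,\mu(W)^{1/4}$. By induction,
$$V\big(D(1-2^{-j})\big)\le2^{-20j}\mu(W).$$
Hence $V(D)=0$. Since $F$ is continuous, $F\le D$. ∎

## 5. The metric near a contracted point

In this section $S$ is finite. Choose disjoint unit coordinate balls around the points of $\pi(Z)$, whose closures have preimages in $U$. Work in one such ball $\mathbb B$, and identify the punctured ball $\mathbb B^*$ with its preimage.

Up to constants, $e^\psi$ lies between two positive powers of $|z|$. Also $\omega_0$ is bounded by a negative power of $|z|$ times the Euclidean metric.

**Lemma 5.1.** *There are a bounded family $h_t\in C^\infty(M)$ and a smooth psh function $\chi$ on $\mathbb B^*$, with $0\le\chi\le C|z|^a$ for some $a>0$, such that $\gamma_t=P_t+dd^ch_t$ satisfies*
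$$(dd^c\chi)^2>\omega(t)^2,\qquad\gamma_t\ge-dd^c\chi\qquad(0\le t\le S),$$
$$\gamma_t\le dd^c\chi\qquad(T_{k(S)}\le t\le S).$$

*Proof.* The divisor $Z$ has simple normal crossings, and its dual graph is a forest. On each component $\Gamma$, solve a Poisson equation to make $P_t|_\Gamma+dd^ch_t$ a constant multiple of a fixed area form. As the graph is a forest, the additive constants can be chosen so that these functions agree at the nodes. They then extend smoothly to $M$.

All these choices can be made linearly in $P_t$, so the family $h_t$ is bounded. We have $\gamma_t|_\Gamma\ge0$, with equality for $T_{k(S)}\le t\le S$.

Put
$$\varsigma=\prod_{\Gamma\subset Z}|s_\Gamma|,\qquad\omega_{\log}=\kappa+\sum_{\Gamma\subset Z}dL_\Gamma\wedge d^cL_\Gamma.$$
Near a smooth point, write $Z=\{x_2=0\}$. There $\omega_{\log}$ is uniformly equivalent to the metric with unitary frame $\partial_1,x_2\partial_2$. Near a node, write $Z=\{x_1x_2=0\}$. The corresponding frame is $x_1\partial_1,x_2\partial_2$.

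The condition on $\{x_2=0\}$ gives $(\gamma_t)_{1\bar1}\ge-C|x_2|$. At a node we also have $(\gamma_t)_{2\bar2}\ge-C|x_1|$. Evaluating in the above frames gives
$$\gamma_t\ge-C\varsigma\,\omega_{\log},\qquad(\varsigma\,\omega_{\log})^2\ge c\,\omega_0^2.$$
When the restrictions $\gamma_t|_\Gamma$ vanish, the same argument gives $\gamma_t\le C\varsigma\,\omega_{\log}$.

Let $\psi'$ range over $\psi$ and the functions $\psi+\epsilon L_\Gamma$, for $\Gamma\subset Z$. Choose $\epsilon>0$ so small that $dd^c\psi'\ge\kappa/2$ for each of them. For small $b'>0$, we have $e^{b'\psi'}\ge c\varsigma$, and so
$$dd^c\sum_{\psi'}e^{b'\psi'}\ge c\varsigma\Big(\kappa+\sum_{\psi'}d\psi'\wedge d^c\psi'\Big)\ge c'\varsigma\,\omega_{\log}.$$
Take $\chi$ to be a large multiple of $\sum e^{b'\psi'}$, and use (3.7). ∎

**Proposition 5.2.** *The potential $\varphi$ is bounded on $\mathcal M\cap\{t\le S\}$. Moreover, there is $a'>0$ such that the length distance $d_t$ of $(M\setminus Z,\omega(t))$ satisfies*
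$$\operatorname{diam}_{d_t}\mathbb B_r^*\le Cr^{a'}\qquad(T_{k(S)}\le t\le S) \tag{5.1}$$
*for all small $r$.*

*Proof.* Put $u=\varphi-h_t$, so that $\omega=\gamma_t+dd^cu$. We use the following observation twice:

> If $g$ is smooth and psh on an open subset of $\mathbb B^*$, then $g+2\chi-u$ has no local maximum there.

Indeed, at such a maximum we would have $\omega\ge\gamma_t+2dd^c\chi\ge dd^c\chi$. This contradicts $(dd^c\chi)^2>\omega^2$.

**Boundedness.** Take $g=\delta\psi$, with $0<\delta<1$. By (3.2), $g+2\chi-u$ tends to $-\infty$ at the origin, and it is bounded above on $\partial\mathbb B$ independently of $\delta$. Letting $\delta\to0$ gives $u\ge-C$. Together with (3.2), this bounds $\varphi$ on $(M\setminus Z)\times[0,S]$. By continuity, it is bounded on $\mathcal M\cap\{t\le S\}$.

**Decay of the oscillation.** From now on, let $t\ge T_{k(S)}$. Then
$$0<\omega\le dd^c(u+\chi). \tag{5.2}$$
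By (3.3), boundedness of $u$, and the interior gradient estimate for the Euclidean Laplacian, there is $n\ge1$ such that
$$|\omega|+|\nabla u|\le C|z|^{-n}\qquad(0<|z|\le3/4). \tag{5.3}$$
These norms are Euclidean.

We use a translation argument in the manner of Walsh [Wa]. Let $\rho\le\frac12$, and let $\zeta\in\mathbb C^2$ satisfy $|\zeta|\le\rho/2$. Apply the observation on $\mathbb B_\rho\setminus\{0,-\zeta\}$ with
$$g(z)=(u+\chi)(z+\zeta)+\delta\log|z|+\delta\log|z+\zeta|.$$
Use (5.3) on $\partial\mathbb B_\rho$ and let $\delta\to0$. This gives
$$u(z+\zeta)-u(z)\le C\rho^a+C|\zeta|\rho^{-n}.$$
Take $|\zeta|\le2r$ and $\rho=r^{1/(n+a)}$. With $a_1=a/(n+a)$, we obtain for small $r$
$$\operatorname{osc}_{\mathbb B_r^*}(u+\chi)\le Cr^{a_1}. \tag{5.4}$$

**Distances.** We use a Morrey-type argument, as in [Li]. Let $F=d_t(x_0,\cdot)$ for any $x_0\in M\setminus Z$. By (5.2), $|\nabla F|^2\le C\Delta(u+\chi)$ almost everywhere.

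Let $|x|=r$ and $s\le r/4$. Integrate against a cutoff supported in $B(x,2s)$, and use (5.4). This gives
$$\int_{B(x,s)}|\nabla F|^2\le Cs^2r^{a_1}.$$
By the Poincaré inequality, the mean oscillation of $F$ on $B(x,s)$ is at most $Cr^{a_1/2}$. In particular, its averages over successive dyadic balls differ by at most $Cr^{a_1/2}$.

After $O(|\log r|)$ halvings, the radius is at most $r^{n+1}$. On that ball, (5.3) bounds the oscillation of $F$ by $Cr$. Hence $F(x)$ differs from its average on $B(x,r/4)$ by at most $Cr^{a_1/2}|\log r|$.

Any two points of the shell $\{r/2\le|z|\le r\}$ are connected by a bounded chain of such balls, with overlaps of comparable volume. So the oscillation of $F$ on this shell is at most $Cr^{a_1/3}$. Summing over dyadic shells proves (5.1). ∎

## 6. Proof of Theorem A

**Part (1)** follows from Section 3 and Proposition 5.2.

**Part (2).** By (5.1), $d_t$ extends continuously to $M_{k(t)}\times M_{k(t)}$. Distinct points have positive distance, since a path between them crosses a fixed shell on which the metric is smooth. Thus $d_t$ induces the usual compact topology, and this space is the completion.

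**Part (3).** We use the following elementary lemma.

**Lemma 6.1.** *Let $X$ be a compact connected complex surface, possibly with isolated quotient singularities. Let $Y$ be a finite set containing the singularities. Suppose that metrics $g_j$ converge locally uniformly to a metric $g$ on $X\setminus Y$, and let $d_j,d$ be their length distances. Assume that for every $\epsilon>0$, the points of $Y$ have punctured neighborhoods of diameter at most $\epsilon$, for $d$ and for all sufficiently late $d_j$. Then $d_j\to d$ uniformly. In particular, the completions converge in the Gromov–Hausdorff sense.*

*Proof.* Follow a path in $X\setminus Y$. When it meets the closure of one of the neighborhoods, jump to its last visit there. There are at most $|Y|$ jumps. The remaining pieces lie in a fixed compact subset of $X\setminus Y$. So for large $j$,
$$d_j\le(1+\epsilon)d+|Y|\epsilon,\qquad d\le(1+\epsilon)d_j+|Y|\epsilon.$$
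Since $d$ is bounded, the lemma follows. ∎

Lemma 6.1 and (5.1) give continuity on each $[T_k,T_{k+1})$.

For $t\uparrow T_k$, take $S=T_k$, so that $Z=Z_k$. Removing a finite union of complex curves does not change Riemannian distances. Hence $(M_{k-1},d_t)$ is also the completion of $(M\setminus Z,\omega(t))$.

Let $W_r$ be the preimage of the union of the balls $\mathbb B_r$. For small $r$, Proposition 4.1 puts every point of $\mathbb B_r^*$ within $d_t$-distance $C\mu(W_r)^{1/20}$ of $\partial\mathbb B_r$.

This sphere is compact in $M\setminus Z$. Join the points of a fine finite net on it by almost minimizing paths for $d_{T_k}$. Smooth convergence near the sphere and these paths, together with (5.1), gives
$$\limsup_{t\uparrow T_k}\operatorname{diam}_{d_t}\partial\mathbb B_r\le Cr^{a'}.$$
Therefore
$$\limsup_{t\uparrow T_k}\operatorname{diam}_{d_t}\mathbb B_r^*\le Cr^{a'}+C\mu(W_r)^{1/20}. \tag{6.1}$$
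The right side tends to zero with $r$. Lemma 6.1 proves left continuity.

**Part (4).** Only the volume statement remains. Let $\omega_0$ be Gauduchon and $T^*<\infty$. Then $dd^cP_t=0$, so the approximate metrics have total mass $\int(P_t+\varepsilon\omega_0)^2$. Fatou's lemma gives $\int\omega(t)^2\le\int P_t^2$.

Let $P=\lim_{t\to T^*}P_t$, and suppose $\int P^2>0$. Choose $\delta>0$ with $\int(P-s\omega_0)^2>0$ for $0\le s\le\delta$. For each Gauduchon $\omega_G$, (F5) shows that $\int(P-s\omega_0)\wedge\omega_G$ does not vanish on this interval. It is nonnegative at $s=0$, since $P$ is a limit of ample forms. It is therefore positive at $s=\delta$.

By (F5), $P$ is big. Hence $\alpha_{T^*}=P+\theta_{N_{T^*}}$ is big. This contradicts the definition of $T^*$, since bigness is an open condition. So the volume tends to zero.

**Part (5).** Use the infinite-time setting, and write $\dot P=-\operatorname{Ric}(\omega_0)-\theta_{E_m}$. By (3.2) and (3.6), $\Phi/t-2\log t$ decreases to a locally bounded limit $\Phi_\infty$ on $M\setminus Z$.

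The function $\Phi_\lambda$ solves the equation in (F3), with background $\lambda^{-1}\omega_0-t\operatorname{Ric}(\omega_0)$. By (3.3) and (F3), it converges locally smoothly to $t\Phi_\infty+2t\log t$ as $\lambda\to\infty$, for $t>0$. Put $\varphi_\infty=\Phi_\infty+2-L_{E_m}$. Then $\omega(t)/t\to\dot P+dd^c\varphi_\infty>0$ locally smoothly, and
$$(\dot P+dd^c\varphi_\infty)^2=e^{\varphi_\infty+L_{E_m}}\omega_0^2,\qquad\delta\psi-C_\delta\le\varphi_\infty\le C\quad\text{for all }\delta>0. \tag{6.2}$$

The canonical model has an orbifold Kähler metric with $\operatorname{Ric}(\omega_{KE})=-\omega_{KE}$ [Ko]. The function
$$\varphi_{KE}=\log(\omega_{KE}^2/\omega_0^2)-L_{E_m}$$
is bounded, because $M_m$ is a crepant resolution of the canonical model. It satisfies $\dot P+dd^c\varphi_{KE}=\omega_{KE}$, so it also solves (6.2).

By (3.1), the equation in (6.2) has a subsolution $\xi=f+\delta_0\psi-C$, with $f$ smooth. For two solutions $\varphi_1,\varphi_2$ of (6.2) and $0<a<1$, the function $(1-a)\varphi_1+a\xi-\varphi_2$ tends to $-\infty$ at $Z$. By concavity and the maximum principle, it is nonpositive. Letting $a\to0$ and exchanging the two solutions gives $\varphi_\infty=\varphi_{KE}$.

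Small orbifold balls have small diameter, and Proposition 4.1 holds uniformly for $\omega(t)/\ell$. The argument for (6.1) and Lemma 6.1 now give Gromov–Hausdorff convergence. ∎

## 7. Proof of Theorem B

### Hopf surfaces can shrink to a point

On $\mathbb C^2\setminus0$, put
$$\rho=\log|z|^2,\qquad\omega_{FS}=dd^c\rho,\qquad h=|z_1|^2/|z|^2,\qquad\vartheta=\partial\rho+i\epsilon\,\partial h,$$
where $\epsilon\in\mathbb R$. The metrics
$$\omega(t)=i\vartheta\wedge\bar\vartheta+(1-2t)\omega_{FS},\qquad0\le t<\tfrac12,$$
descend to $H$. When $\epsilon=0$, the metric $\omega(0)$ is the standard one, $\omega_H=|z|^{-2}dd^c|z|^2$.

Since $h$ and $\omega_{FS}$ are pulled back from $\mathbb P^1$, we have $\omega(t)^2=(1-2t)\omega_H^2$. Thus $\operatorname{Ric}(\omega(t))=2\omega_{FS}$. So $\omega(t)$ solves (1.1), with $T=\frac12$.

From $dd^ch=(1-2h)\omega_{FS}$, we obtain
$$d\vartheta=\big(i-\epsilon(1-2h)\big)\omega_{FS}. \tag{7.1}$$
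In particular, $\partial\bar\partial(\vartheta\wedge\bar\vartheta)=d\vartheta\wedge d\bar\vartheta=0$. So the metrics are Gauduchon.

The form $\vartheta$ is a connection on the principal $\mathbb C^*$-bundle $\mathbb C^2\setminus0\to\mathbb P^1$. If $\epsilon\ne0$, its curvature values (7.1) span $\mathbb C$ over $\mathbb R$. By the Ambrose–Singer theorem, its holonomy group is all of $\mathbb C^*$.

Any two points of $H$ can therefore be joined by a piecewise smooth path tangent to $\ker\vartheta$. The $\omega(t)$-length of such a path is a constant times $\sqrt{1-2t}$. Since $\omega(t)\le\omega(0)$, the distance functions are equicontinuous, so they tend to zero uniformly. Taking $\epsilon\neq0$ small proves (1).

### Failure of the Type I bound

On $\mathbb P^1\times\mathbb P^1$, put $x=\log|z_1|^2$ and $y=\log|z_2|^2$. Represent torus-invariant $(1,1)$-forms by Hermitian matrices in the coframe $dz_1/z_1,\ dz_2/z_2$. For an invariant function, $dd^c$ is then its *real* Hessian in $(x,y)$.

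The two Fubini–Study forms $\omega_1,\omega_2$ have diagonal entries $e(x),e(y)$ respectively, where
$$e(x)=\frac{\exp x}{(1+\exp x)^2},\qquad\int_{\mathbb R}e\,dx=1,\qquad e\le1.$$

Let $a=\exp(-2/|z_2|^2)$. Choose a smooth function $\nu(y)\ge0$ equal to $1/|y|$ for $y\le-1$ and to zero for $y\ge0$. Put $b=\sqrt a\,\nu$ and $K=\int\nu^2dy<\infty$. Define
$$P=\begin{pmatrix}a(y)e(x)&i\,b(y)e(x)\\-i\,b(y)e(x)&Ke(y)\end{pmatrix}.$$
This form is smooth on $\mathbb P^1\times\mathbb P^1$. Indeed, $e(x)\,dz_1/z_1$ is smooth on $\mathbb P^1$, while $b$ is flat at $z_2=0$ and vanishes near infinity.

For $\epsilon>0$, the function $G_\epsilon=b^2/(a+\epsilon)$ is the coefficient of a smooth form on the second factor. This form is equivalent to $K_\epsilon\omega_2$, where $K_\epsilon=\int G_\epsilon\,dy\le K$. Also
$$\begin{pmatrix}(a+\epsilon)e(x)&i\,b\,e(x)\\-i\,b\,e(x)&G_\epsilon\end{pmatrix}\ge0.$$
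Hence $P+2\epsilon(\omega_1+\omega_2)$ is equivalent to an invariant form bounded below by $\epsilon(\omega_1+\omega_2)$.

Choose an invariant Hermitian metric $\omega_0\sim P+2(\omega_1+\omega_2)$. Then
$$\alpha_t\sim P+2(1-t)(\omega_1+\omega_2).$$
This is ample for $t<1$, and it has degree zero on $\{z_2=0\}$ at $t=1$. Thus $T=1$.

By uniqueness, the flow is torus-invariant. With $\epsilon=2(1-t)$, write
$$\omega(t)=P+\epsilon(\omega_1+\omega_2)+dd^cu=(g_{jk}).$$
Here $u$ is invariant, and it differs by a uniformly bounded function from $\varphi=\int_0^t\log(\omega^2/\omega_0^2)\,ds$.

A real Hessian does not change the imaginary off-diagonal entry. Therefore
$$g_{11}g_{22}\ge b^2e(x)^2,\qquad\int g_{11}\,dx=a+\epsilon.$$
Put
$$v(y)=\int u(x,y)e(x)\,dx+(K+\epsilon)\log(1+\exp y).$$
By Cauchy–Schwarz,
$$v''=\int g_{22}\,e(x)\,dx\ge c\,\frac{b^2}{a+\epsilon},\qquad c=\Big(\int e(x)^{3/2}dx\Big)^2.$$
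Smoothness at $z_2=0$ gives $v'(-\infty)=0$. Hence
$$v(0)-v(-\infty)=\int_{-\infty}^0|y|\,v''\,dy\ge c\int_{-\infty}^{-1}\frac{a}{a+\epsilon}\,\frac{dy}{|y|}.$$
By monotone convergence, the right side tends to infinity as $t\to1$. Thus $\operatorname{osc}\varphi(t)\to\infty$.

Finally, $\ddot\varphi=-R$ and $\varphi(0)=\dot\varphi(0)=0$. It follows that
$$\int_0^1(1-t)\sup_M|R(t)|\,dt=\infty.$$
The evolution equation $(\partial_t-\operatorname{tr}_\omega dd^c)R=|\operatorname{Ric}|^2$ gives $R\ge-C$. So no bound $R\le C(1-t)^{-p}$ with $p<2$ is possible. ∎
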